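\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath,fullpage}

\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mincut}{min-cut}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calS}{\mathcal{S}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Optimal Cut Sparsifiers in Polynomial Time,\\ Excluded Minors and Electrical Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Makarychev and Makarychev (2010) gave a polynomial-time algorithm that finds vertex cut and flow sparsifiers of quality $O(\log k/\log\log k)$ for $k$ terminals. On graphs of genus $g$ the quality is $O(\log g)$, and with recent decomposition theorems it is $O(\log r)$ on $K_r$-minor-free graphs.

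For cut sparsifiers, we improve all three bounds at least quadratically. We give a single deterministic polynomial-time algorithm with quality
\[
O\Bigl(\min\Bigl\{\sqrt{\log k/\log\log k},\ \sqrt{\log g/\log\log g},\ \sqrt{\log r}\Bigr\}\Bigr).
\]
The first two bounds are optimal up to a constant factor, and the third is optimal up to a factor of $O(\sqrt{\log\log r})$. The bounds in terms of $g$ and $r$ are new even as existential statements. The algorithm computes Schur complements of electrical networks, and we analyze it with an entropy inequality. The same argument shows that Lipschitz maps from $M$-doubling sets to $\ell_1$ extend with a loss of $O(\sqrt{\log M})$, which is also optimal.
\end{abstract}

\section{Introduction}

This paper is about constructing \emph{vertex cut sparsifiers}, a notion due to Moitra (2009). We are given a weighted graph $G=(V,\alpha)$ and a set $U\subset V$ of $k$ terminals. We want a graph $H=(U,\beta)$ in which every cut is within a factor $Q$, called the quality, of the cheapest cut in $G$ that splits the terminals in the same way. An algorithm for a terminal cut problem can then be run on $H$ in place of $G$, at the price of a factor $Q$. For this to be useful, we must be able to compute $H$ efficiently.

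Moitra proved that sparsifiers of quality $O(\log k/\log\log k)$ exist, and Leighton and Moitra (2010) extended this to flow sparsifiers. Makarychev and Makarychev (2010) attained the same bound in polynomial time, as did Charikar, Leighton, Li and Moitra (2010) and Englert et al.\ (2014). The algorithm of Makarychev and Makarychev has quality $O(\log g)$ on graphs of genus $g$. Combined with the decompositions of Conroy and Filtser (2025), it has quality $O(\log r)$ on $K_r$-minor-free graphs. All these guarantees come from the integrality gap of the metric relaxation of 0-extension. Chen and Zhu (2026) showed that this gap is $\Omega(\log^{1-\varepsilon}k)$ for every $\varepsilon>0$, so this analysis cannot give a smaller power of $\log k$.

Makarychev and Makarychev also showed that better cut sparsifiers would follow from a positive answer to a question of Ball (1992). Naor (2026) answered that question; see also OpenAI (2026). Using a result of Chang, Naor and Ren (2025), he concluded that cut sparsifiers of quality $O(\sqrt{\log k})$ exist. The reduction applies the minimax theorem to exponentially many cut constraints, and it does not provide an efficient construction. The best published lower bound is $\Omega(\sqrt{\log k}/\log\log k)$. It appears in Makarychev and Makarychev (2010) and rests on work of Figiel, Johnson and Schechtman (1988).

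We give a deterministic polynomial-time algorithm that finds cut sparsifiers of quality $O(\sqrt{\log k/\log\log k})$. The same algorithm has quality $O(\sqrt{\log g/\log\log g})$ on graphs of genus $g$ and $O(\sqrt{\log r})$ on $K_r$-minor-free graphs. In particular, it has quality $O(\sqrt{\log w})$ on graphs of treewidth $w$. Only the graph induced on the non-terminals has to satisfy these conditions, and the algorithm does not need an embedding or a decomposition of it. To our knowledge, it was not known before that such sparsifiers exist for these families.

In Section~\ref{sec:lip}, we show that the bounds in terms of $k$ and $g$ are optimal, even with unlimited running time. We also derive Lipschitz extension theorems for maps to $\ell_1$. Two things remain open. For excluded minors, our upper and lower bounds differ by a factor of $\sqrt{\log\log r}$. For flow sparsifiers, we can keep the bound $O(\log k/\log\log k)$ (Remark~\ref{rem:flow}), but we do not improve it.

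\medskip
\textbf{Overview of the Algorithm.}
By a standard multiplicative weights argument, it suffices to solve the following problem. Given edge lengths in $G$, find a graph $H$ on $U$ whose cuts are at least as large as the terminal cuts of $G$, and whose total length is not much larger than that of $G$.

We turn $G$ into an electrical network. We multiply the weight of each edge by a factor $\kappa\ge1$, and we let current leak from its endpoints to their nearest terminals, with the weight of the leak divided by $\kappa$. We then eliminate the non-terminals. For every choice of the factors $\kappa$, the result has large enough cuts, up to a constant. The proof is a discrete form of the inequality of Modica and Mortola (1977). The idea of getting $\ell_1$ estimates from a Hilbert space extension followed by a nonlinear map comes from the solutions of Ball's problem cited above.

To bound the length of $H$, we show that current rarely travels far before it leaks out. Ding, Lee and Peres (2013) used padded partitions to bound the displacement of random walks. We need a bound that grows like the square root of the padding parameter. Such a bound is a local version of the estimate of Varopoulos (1985) and Carne (1985), and we prove it by an entropy argument in the spirit of Benjamini, Duminil-Copin, Kozma and Yadin (2015). The $\log\log$ factors come from averaging over scales, as in Fakcharoenphol, Harrelson, Rao and Talwar (2003).

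\begin{definition}[Moitra (2009)]
For $S\subset U$, let $\mincut_G(S)$ be the minimum weight of a cut $(T,V\setminus T)$ in $G$ with $T\cap U=S$. A graph $H=(U,\beta)$ is a $Q$-quality cut sparsifier of $G$ if for every $S\subset U$,
\begin{equation}\label{eq:def}
\mincut_G(S)\le\sum_{p\in S,\ p'\in U\setminus S}\beta_{pp'}\le Q\cdot\mincut_G(S).
\end{equation}
\end{definition}

In asymptotic bounds, we replace each of the parameters $k$, $g$, $r$, $w$, $M$ by $16$ if it is smaller than $16$.

\begin{theorem}\label{thm:main}
There is a deterministic polynomial-time algorithm that, given a graph $G=(V,\alpha)$ with rational weights and a set $U$ of $k$ terminals, finds a $Q$-quality cut sparsifier $H$ together with a routing of $H$ in $G$ with congestion at most $Q$, where
\begin{enumerate}
\item $Q=O(\sqrt{\log k/\log\log k})$ for every $G$;
\item $Q=O(\sqrt{\log g/\log\log g})$ if $G-U$ has genus at most $g$;
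\item $Q=O(\sqrt{\log r})$ if $G-U$ has no $K_r$ minor.
\end{enumerate}
\end{theorem}

\section{Preliminaries}

\subsection{Cuts, Lengths and Routings}

All edges of $G$ have positive weights. Sums over edges, and sums over $\{x,y\}$, count each unordered pair once. For a function $u$ and an edge $e=xy$ with a fixed orientation, we write $\nabla_eu=u(x)-u(y)$.

We say that $H$ \emph{dominates} $G$ if the left inequality in (\ref{eq:def}) holds for all $S$. A convex combination of dominating graphs is dominating. A \emph{routing} of $H$ in $G$ with congestion $Q$ sends $\beta_{pp'}$ units of flow between every two terminals $p,p'$, and puts at most $Q\alpha_e$ units in total on each edge $e$. If such a routing exists, then the right inequality in (\ref{eq:def}) holds.

Let $G$ be connected, let $\ell_e>0$ be edge lengths, and let $d$ be the shortest path metric. We write
\[
\vol(\ell)=\sum_e\alpha_e\ell_e,\qquad \cost_\ell(H)=\sum_{\{p,p'\}}\beta_{pp'}\,d(p,p').
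\]
For a real function $F$ on $V$, let $\alpha(F)=\sum_e\alpha_e|\nabla_eF|$. Define $\beta(f)$ in the same way for a function $f$ on $U$.

\begin{lemma}\label{lem:coarea}
Let $f:U\to\bbR$. If $H$ dominates $G$, then $f$ has an extension $F:V\to[\min f,\max f]$ with $\alpha(F)\le\beta(f)$. If $H$ is a $Q$-quality cut sparsifier, then $\beta(f)\le Q\,\alpha(F)$ for every extension $F$ of $f$.
\end{lemma}
\begin{proof}
Let $s_0<\dots<s_m$ be the values of $f$, and let $T_j$ be a minimum cut for the set $\{f\ge s_j\}$. The function $F=s_0+\sum_j(s_j-s_{j-1})\mathbf 1_{T_j}$ proves the first claim. For the second claim, apply (\ref{eq:def}) to $\{f\ge s\}$, bound the minimum cut by the cut $\{F\ge s\}$, and integrate over $s$.
\end{proof}

\subsection{Random Partitions}

Let $(V,d)$ be a finite metric space, and let $B(x,\rho)$ denote a closed ball. A partition $\calP$ of $V$ is \emph{$\Delta$-bounded} if all its parts have diameter at most $\Delta$. We denote the part containing $x$ by $\calP(x)$.

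\begin{definition}[Padding profile]\label{def:profile}
Let $U\subset V$ and $0<\delta\le1$. A function $b(x,\Delta)\ge1$, defined for $x\in V$ and $\Delta\in\{2^j:j\in\mathbb Z\}$, is a \emph{$\delta$-profile} of $(V,d,U)$ if for every $\Delta$ there is a random $\Delta$-bounded partition $\calP$ such that
\[
\Pr\bigl(B(y,\delta\Delta)\subset\calP(y)\bigr)\ge e^{-b(x,\Delta)}
\quad\text{whenever } d(x,y)\le\delta\Delta \text{ and } d(y,U)\le\Delta/16 .
\]
For an integer $J\ge1$, we let $\bar b_J$ be the supremum, over $x\in V$ and $j\in\mathbb Z$, of the averages $\frac1J\sum_{i=j}^{j+J-1}b(x,2^i)$.
\end{definition}

We use two known results. The first is the padded decomposition theorem for minor-free graphs, stated for a single radius.

\begin{theorem}[Conroy and Filtser (2025)]\label{thm:CF}
There are absolute constants $\delta_0\in(0,1]$ and $C_0\ge1$ with the following property. For every $r\ge3$ and $\Delta>0$, the shortest path metric of a $K_r$-minor-free graph with positive edge lengths has a random $\Delta$-bounded partition with $\Pr(B(y,\delta_0\Delta)\subset\calP(y))\ge r^{-C_0}$ for all $y$.
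\end{theorem}

\begin{theorem}[see Erickson and Whittlesey (2005), Lee and Sidiropoulos (2010)]\label{thm:cutgraph}
A connected graph of genus $g\ge1$ with positive edge lengths contains $O(g)$ shortest paths such that deleting their vertices leaves a planar graph.
\end{theorem}

\section{Networks with Leaks}

In this section, we define the electrical networks used by the algorithm. We then prove the main estimate, which bounds the current between distant points.

\begin{definition}
A \emph{network with leaks} is a graph on a finite set $X$ with edge conductances $c_e\ge0$ and vertex leaks $w_x>0$. Let $L$ be the Laplacian with weights $c_e$, and let $W$ be the diagonal matrix with entries $w_x$. We put
\[
K=(L+W)^{-1}W,\qquad \gamma=WK,\qquad
\calS(f,\phi)=\sum_{\{x,y\}}\gamma_{xy}\bigl(f(x)-f(y)\bigr)\bigl(\phi(x)-\phi(y)\bigr).
\]
\end{definition}

If we join each $x$ to a new boundary vertex by an edge of conductance $w_x$, then $\calS$ is the Schur complement onto the boundary. The matrix $L+W$ is symmetric and strictly diagonally dominant, with positive diagonal and nonpositive off-diagonal entries. Hence its inverse is nonnegative. Since $(L+W)\mathbf 1=W\mathbf 1$, the matrix $K$ is stochastic. Thus $\gamma$ is symmetric and nonnegative, and
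\begin{equation}\label{eq:rows}
\sum_y\gamma_{xy}=w_x .
\end{equation}

\begin{lemma}\label{lem:identity}
Let $f,\phi,v:X\to\bbR$ and $u=Kf$. Then
\[
\calS(f,\phi)=\sum_ec_e\,\nabla_eu\,\nabla_ev+\sum_xw_x\bigl(u(x)-f(x)\bigr)\bigl(v(x)-\phi(x)\bigr).
\]
\end{lemma}
\begin{proof}
We have $Lu+W(u-f)=0$. So the right hand side equals $\phi^TW(f-u)=\phi^T(W-\gamma)f$. By (\ref{eq:rows}), this is $\calS(f,\phi)$.
\end{proof}

\begin{lemma}[Entropy inequality]\label{lem:entropy}
Let $\psi:X\to(0,\infty)$ be a random function with finitely many outcomes. Suppose that $\Exp\psi(x)=1$ for all $x$, and that $|\nabla_e\ln\psi|\le\eta_e$ always holds, where the numbers $\eta_e$ are not random. Then
\[
\Exp\,\calS(\psi,\ln\psi)\le\sum_ec_e\eta_e^2 .
\]
\end{lemma}
\begin{proof}
Let $u=K\psi$. Then $u>0$ and $\Exp u(x)=1$. We apply Lemma~\ref{lem:identity} with $f=\psi$ and $\phi=\ln\psi$, first for $v=\ln\psi$ and then for $v=\ln u$. This gives
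\[
\calS(\psi,\ln\psi)=\sum_ec_e\,\nabla_eu\,\nabla_e\ln\psi,
\qquad
\calS(\psi,\ln\psi)\ge\sum_ec_e\,\nabla_eu\,\nabla_e\ln u .
\]
The logarithmic mean is at most the arithmetic mean. So for $a,a'>0$ and $s\in\bbR$,
\[
2(a-a')s\le\frac{2(a-a')^2}{a+a'}+\frac{a+a'}2s^2\le(a-a')(\ln a-\ln a')+\frac{a+a'}2s^2 .
\]
We use this on each edge $e=xy$ with $a=u(x)$, $a'=u(y)$ and $s=\nabla_e\ln\psi$, and obtain
\[
2\,\calS(\psi,\ln\psi)\le\calS(\psi,\ln\psi)+\sum_{e=xy}c_e\,\frac{u(x)+u(y)}2\,\eta_e^2 .
\]
Taking expectations finishes the proof.
\end{proof}

We apply the lemma to the exponential of a random function of the kind used by Rao (1999). The important feature of the next bound is that it is linear in $b$.

\begin{lemma}[Escape bound]\label{lem:escape}
Consider a network with leaks on a subset $X$ of a finite metric space $(V,d)$. Let $A\subset X$, $b\ge1$ and $\rho,\Delta>0$. Suppose that a random $\Delta$-bounded partition $\calP$ of $V$ satisfies $\Pr(B(x,\rho)\subset\calP(x))\ge e^{-b}$ for all $x\in A$. Let $E_A$ be the set of edges with an endpoint within distance $\rho$ of $A$. Then
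\[
\sum_{x\in A}\ \sum_{y\in X:\,d(x,y)>\Delta}\gamma_{xy}\le\frac{144\,b}{\rho^2}\sum_{e=xy\in E_A}c_e\,d(x,y)^2 .
\]
\end{lemma}
\begin{proof}
Give each part of $\calP$ an independent uniform sign $\sigma$. Define
\[
f(x)=\sigma(\calP(x))\cdot\min\bigl\{d(x,V\setminus\calP(x)),\ \max(0,\rho-d(x,A))\bigr\},
\]
where the distance to the empty set is infinite. If $\calP(x)=\calP(y)$, then $|f(x)-f(y)|\le d(x,y)$. Otherwise, both $|f(x)|$ and $|f(y)|$ are at most $d(x,y)$. So $f$ is always 2-Lipschitz. Let
\[
\lambda=3b/\rho,\qquad Z(x)=\Exp\,e^{\lambda f(x)},\qquad\psi(x)=e^{\lambda f(x)}/Z(x).
\]
The function $\ln Z$ is $2\lambda$-Lipschitz, and so $\ln\psi$ is $4\lambda$-Lipschitz. Also, $\psi=1$ at both endpoints of every edge outside $E_A$. By Lemma~\ref{lem:entropy},
\begin{equation}\label{eq:upper}
\Exp\,\calS(\psi,\ln\psi)\le16\lambda^2\sum_{e=xy\in E_A}c_e\,d(x,y)^2 .
\end{equation}

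We now bound the left hand side from below. The variable $f(x)$ is symmetric, so $Z(x)\ge1$ for all $x$. For $x\in A$, we have $f(x)=\rho$ with probability at least $e^{-b}/2$. Hence $\ln Z(x)\ge2b-\ln2\ge b$ for $x\in A$.

Suppose that $d(x,y)>\Delta$. Then $x$ and $y$ always lie in different parts, and so $\Exp[\psi(x)f(y)]=\Exp[\psi(y)f(x)]=0$. Since $\Exp\psi(x)=\Exp\psi(y)=1$, we get
\begin{align*}
\Exp\bigl[(\psi(x)-\psi(y))(\ln\psi(x)-\ln\psi(y))\bigr]
&=\lambda\Exp[\psi(x)f(x)]+\lambda\Exp[\psi(y)f(y)]\\
&\ge\ln Z(x)+\ln Z(y).
\end{align*}
The inequality holds because $\lambda\Exp[\psi(x)f(x)]-\ln Z(x)=\Exp[\psi(x)\ln\psi(x)]\ge0$. All other pairs contribute nonnegative terms to $\calS(\psi,\ln\psi)$. Therefore,
\[
\Exp\,\calS(\psi,\ln\psi)\ge b\sum_{x\in A}\ \sum_{y:\,d(x,y)>\Delta}\gamma_{xy}.
\]
Together with (\ref{eq:upper}), this proves the lemma.
\end{proof}

\section{Algorithms}

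In this section, we prove Theorem~\ref{thm:main}. We first construct a dominating graph of small cost for fixed edge lengths. We then compute profiles for the three families of graphs. Finally, we combine the graphs obtained for different lengths. Until the last step, we assume that $G$ is connected and $k\ge2$.

\subsection{Dominating Graphs of Small Cost}

\begin{theorem}\label{thm:oracle}
Let $\ell$ be positive edge lengths, let $d$ be their shortest path metric, and let $J\ge1$ be an integer. There is a graph $H$ that dominates $G$ and satisfies, for every $\delta$-profile $b$ of $(V,d,U)$,
\[
\cost_\ell(H)\le O\Bigl(2^J+\frac{\bar b_J}{\delta^2\,2^J}\Bigr)\vol(\ell).
\]
For rational $\alpha$ and $\ell$, the graph $H$ can be found deterministically in time polynomial in $J$ and the input size. The algorithm does not use $b$ or $\delta$.
\end{theorem}

We give a random construction and derandomize it at the end. Let $q=2^J$. For $x\in V$, let $\pi(x)$ be a nearest terminal and let $t_x=d(x,\pi(x))$.

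\medskip\noindent\textbf{Scales.}
Choose $\tau\in[0,1)$ and $i\in\{0,\dots,J-1\}$ uniformly and independently. For a terminal $x$, let $R(x)=0$. For a non-terminal $x$, let $R(x)=2^j$, where $j$ is the least integer such that
\[
j\ge\lceil\log_2t_x+\tau\rceil+4\qquad\text{and}\qquad j\equiv i\pmod J .
\]
These scales have three properties.
\begin{itemize}
\item[(R1)] $16t_x\le R(x)\le32q\,t_x$.
\item[(R2)] For a non-terminal $x$ and a fixed $\tau$, the number $\log_2R(x)$ is uniform on $J$ consecutive integers.
\item[(R3)] If $e=xy$ is an edge with $t_x\le t_y$ and $t_y>0$, then $\Pr(R(x)\ne R(y))\le3\ell_e/t_y$.
\end{itemize}
The first two are immediate. For (R3), note that $t_y-t_x\le\ell_e$. If $t_x\le t_y/2$, then the bound exceeds $1$. Otherwise, the probability is at most $\log_2(t_y/t_x)\le\ell_e/(t_x\ln2)\le3\ell_e/t_y$.

\medskip\noindent\textbf{The network.}
We say that an edge $e=xy$ is \emph{kept} if $R(x)=R(y)\ge q\ell_e$, and \emph{removed} otherwise. For a kept edge, let
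\[
\kappa_e=\frac{R(x)}{q\ell_e}\ge1,\qquad c_e=\kappa_e\alpha_e .
\]
For a removed edge, let $\kappa_e=1$ and $c_e=0$. The leaks are $w_x=\sum_{e\ni x}\alpha_e/\kappa_e$. This defines a network with leaks on $V$. All edges at terminals are removed, and the matrices $L+W$ and $\gamma$ are block diagonal with respect to the sets $V_R=\{x:R(x)=R\}$.

\medskip\noindent\textbf{The graph $H$.}
For each pair $\{x,y\}\subset V$, add weight $14\gamma_{xy}$ between $\pi(x)$ and $\pi(y)$. For each removed edge $e=xy$, add weight $\alpha_e$ between $\pi(x)$ and $\pi(y)$. Discard loops.

\begin{lemma}\label{lem:dom}
For all $\tau$ and $i$, the graph $H$ dominates $G$.
\end{lemma}
\begin{proof}
Fix $S\subset U$. Let $f(x)=\mathbf 1_S(\pi(x))$, $u=Kf$ and $\varepsilon_x=|u(x)-f(x)|$. Terminals are isolated in the network, so $u=f$ on $U$. Choose $\theta\in[1/3,2/3]$ uniformly and let $T=\{x:u(x)>\theta\}$. Then $T\cap U=S$.

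Consider a kept edge $e=xy$. It is cut by $T$ with probability at most $3|\nabla_eu|$. It can be cut only if the interval between $u(x)$ and $u(y)$ meets $[1/3,2/3]$, and in that case $\varepsilon_x+|\nabla_eu|\ge1/3$. Since $\kappa_e\ge1$,
\[
\Pr(e\text{ is cut})\le9|\nabla_eu|\,(\varepsilon_x+|\nabla_eu|)\le14\bigl(\kappa_e(\nabla_eu)^2+\varepsilon_x^2/\kappa_e\bigr).
\]
If a removed edge $e=xy$ is cut, then $f(x)\ne f(y)$, or $\varepsilon_x\ge1/3$, or $\varepsilon_y\ge1/3$. So for such an edge,
\[
\Pr(e\text{ is cut})\le|\nabla_ef|+9\varepsilon_x^2+9\varepsilon_y^2 .
\]
Hence the expected weight of the cut $T$ is at most
\[
14\Bigl(\sum_ec_e(\nabla_eu)^2+\sum_xw_x\varepsilon_x^2\Bigr)+\sum_{e\text{ removed}}\alpha_e|\nabla_ef| .
\]
By Lemma~\ref{lem:identity} with $\phi=f$ and $v=u$, the expression in parentheses is $\calS(f,f)$. Thus the whole sum is the weight of the cut $(S,U\setminus S)$ in $H$.
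\end{proof}

\begin{lemma}\label{lem:cost}
For every $\delta$-profile $b$, we have $\Exp\cost_\ell(H)\le O\bigl(q+\bar b_J/(\delta^2q)\bigr)\vol(\ell)$.
\end{lemma}
\begin{proof}
We start with the quantity
\[
\Lambda=\sum_xw_xR(x)=\sum_{e=xy}\alpha_e\,\frac{R(x)+R(y)}{\kappa_e}.
\]
An edge with $R(x)=R(y)$ contributes at most $2q\alpha_e\ell_e$, whether it is kept or removed. An edge with $R(x)\ne R(y)$ contributes at most $64q\alpha_e\max(t_x,t_y)$, by (R1). So (R3) gives $\Exp\Lambda\le194\,q\vol(\ell)$.

We have $d(\pi(x),\pi(y))\le t_x+t_y+d(x,y)$. Hence the edges of $H$ that come from removed edges cost at most $\vol(\ell)+\Lambda$.

If $x\ne y$ and $\gamma_{xy}>0$, then $x,y\in V_R$ for some $R>0$. For such a pair, (R1) gives
\[
d(\pi(x),\pi(y))\le2R+\sum_{s\ge0}2^sR\cdot\mathbf 1[d(x,y)>2^sR].
\]
Let $F_R(\Delta)$ be the sum of $\gamma_{xy}$ over all ordered pairs $x,y\in V_R$ with $d(x,y)>\Delta$. By (\ref{eq:rows}),
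\begin{equation}\label{eq:split}
\sum_{\{x,y\}}\gamma_{xy}\,d(\pi(x),\pi(y))\le\Lambda+\sum_{R>0}\sum_{s\ge0}2^sR\cdot F_R(2^sR).
\end{equation}

Fix $R>0$ and $\Delta=2^sR$, and let $\calP$ be the partition from Definition~\ref{def:profile}. Every $y\in V_R$ satisfies $d(y,U)\le\Delta/16$. So the number
\[
b^*(y)=\max\bigl\{1,\ -\ln\Pr(B(y,\delta\Delta)\subset\calP(y))\bigr\}
\]
is at most $b(x,\Delta)$ for every $x$ with $d(x,y)\le\delta\Delta$. Partition $V_R$ into the sets
\[
A_j=\{y\in V_R:2^{j-1}<b^*(y)\le2^j\},\qquad j\ge0.
\]
Apply Lemma~\ref{lem:escape} to the network on $V_R$ and the set $A_j$, with $\rho=\delta\Delta$ and with $2^j$ in place of $b$. If $x$ is within distance $\delta\Delta$ of $A_j$, then $2^j<2b(x,\Delta)$. So for a given $x$, these values $2^j$ add up to at most $4b(x,\Delta)$. A kept edge $e=xy$ in $V_R$ satisfies $c_ed(x,y)^2\le c_e\ell_e^2=\alpha_e\ell_eR/q$. Summing over $j$, we get
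\[
\Delta\,F_R(\Delta)\le\frac{576}{\delta^2q}\,2^{-s}\sum_{\text{kept }e=xy\text{ in }V_R}\alpha_e\ell_e\bigl(b(x,2^sR)+b(y,2^sR)\bigr).
\]
Thus the double sum in (\ref{eq:split}) is at most
\[
\frac{576}{\delta^2q}\sum_{s\ge0}2^{-s}\sum_{e=xy:\ x,y\notin U}\alpha_e\ell_e\bigl(b(x,2^sR(x))+b(y,2^sR(y))\bigr).
\]
By (R2), $\Exp\,b(x,2^sR(x))\le\bar b_J$ for every non-terminal $x$. So the expectation of this sum is $O(\bar b_J/(\delta^2q))\vol(\ell)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:oracle}]
As $\tau$ increases from $0$ to $1$, each number $\lceil\log_2t_x+\tau\rceil$ changes at most once. The change occurs when $2^\tau t_x$ passes a power of two. So the function $R$ has at most $J(|V|+1)$ outcomes, and we can list them by comparing rational numbers. For each outcome we compute $H$ with one matrix inversion, and we return the graph of least cost. The theorem follows from Lemmas~\ref{lem:dom} and~\ref{lem:cost}.
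\end{proof}

\subsection{Padding Profiles of Graphs}

The partitions below are variants of those of C\u{a}linescu, Karloff and Rabani (2005) and of Lee and Sidiropoulos (2010).

\begin{lemma}\label{lem:profiles}
Let $d$ be the shortest path metric of $G$ for arbitrary positive lengths. In each of the following cases, $(V,d,U)$ has a $\delta$-profile, with $\delta$ an absolute constant, such that for all $J\ge1$:
\begin{enumerate}
\item $\bar b_J=O(1+(\log k)/J)$ for every $G$;
\item $\bar b_J=O(1+(\log g)/J)$ if $G$ has genus at most $g$;
\item $\bar b_J=O(\log r)$ if $G$ has no $K_r$ minor.
\end{enumerate}
\end{lemma}
\begin{proof}
Case 3 follows from Theorem~\ref{thm:CF}, with $b=C_0\ln r$.

\emph{Case 1.} Let $\delta=1/8$ and $N(x,\rho)=\max\{1,|U\cap B(x,\rho)|\}$. Order the terminals at random. Assign each vertex to the first terminal within distance $\Delta/2$ of it, and make the unassigned vertices singletons. This partition is $\Delta$-bounded.

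Let $d(x,y)\le\Delta/8$ and $d(y,U)\le\Delta/16$. Then $B(x,\Delta/4)$ contains a terminal, and it contains $B(y,\Delta/8)$. If the first terminal of $B(x,\Delta)$ lies in $B(x,\Delta/4)$, then all of $B(x,\Delta/4)$ is assigned to it. Therefore,
\[
b(x,\Delta)=1+\ln\frac{N(x,\Delta)}{N(x,\Delta/4)}
\]
is a profile. The sum of the logarithms over all $\Delta$ telescopes and is at most $2\ln k$.

\emph{Case 2.} If $G$ is planar, we use Case 3. Otherwise, take the shortest paths $S_1,\dots,S_a$ from Theorem~\ref{thm:cutgraph}, where $a=O(g)$. Let $G_0$ be the remaining planar graph, and let $s_j$ be an endpoint of $S_j$. Let $\delta=\min\{\delta_0,1/128\}$. Now let $N(x,\rho)$ be the number of paths within distance $\rho$ of $x$, or $1$ if there are none.

Choose $\rho\in\{\Delta/64,\Delta/8\}$, a shift $\xi\in[0,1)$ and an order of the paths, uniformly and independently. Assign each vertex to the first path within distance $\rho$ of it. Split the vertices $v$ assigned to $S_j$ according to the value of $\lfloor4d(v,s_j)/\Delta+\xi\rfloor$. Since $S_j$ is a shortest path, each resulting part has diameter at most $\Delta/4+4\rho\le\Delta$. The unassigned vertices lie in $G_0$. We split them by independent partitions of the components of $G_0$, given by Theorem~\ref{thm:CF} with $r=5$. Distances in $G_0$ are at least those in $G$, so the whole partition is $\Delta$-bounded.

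Let $d(x,y)\le\delta\Delta$ and $B=B(y,\delta\Delta)$. Suppose first that no path is within distance $\Delta/32$ of $y$. Then $B$ is also the ball of radius $\delta\Delta$ around $y$ in $G_0$, and it is unassigned when $\rho=\Delta/64$. So $B\subset\calP(y)$ with probability at least $5^{-C_0}/2$.

Otherwise, some path is within distance $\Delta/16$ of $x$. Suppose that $\rho=\Delta/8$, and that the first of the paths within distance $\Delta/4$ of $x$ is within distance $\Delta/16$ of $x$. Then all of $B$ is assigned to this path. The shift splits $B$ with probability at most $8\delta\le1/2$. Therefore,
\[
b(x,\Delta)=2+C_0\ln5+\ln\frac{N(x,\Delta/4)}{N(x,\Delta/16)}
\]
is a profile. The last term sums over all $\Delta$ to at most $2\ln a$.
\end{proof}

\subsection{From Cost to Congestion}

The next lemma is the multiplicative weights argument used by R\"acke (2008) and by Englert et al.\ (2014). We include the proof for completeness.

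\begin{lemma}\label{lem:mwu}
Suppose that a deterministic polynomial-time procedure finds, for all positive rational lengths $\ell$, a dominating graph $H$ with $\cost_\ell(H)\le Q\vol(\ell)$. Then we can find a dominating graph and a routing of it with congestion at most $9Q$ in deterministic polynomial time, without knowing $Q$.
\end{lemma}
\begin{proof}
Let $m$ be the number of edges and let $D=2\lceil\log_2(2m)\rceil$. We maintain loads $z_e$, initially zero, and repeat the following round until $\max_ez_e\ge D$. In round $j$, call the procedure with $\ell_e=2^{\lfloor z_e\rfloor}/\alpha_e$, and route its output $H_j$ along shortest paths. Let $\nu_e$ be the flow on $e$ divided by $\alpha_e$. Since $G$ is connected and $k\ge2$, the graph $H_j$ has an edge, and so $\nu\ne0$. Put $\mu_j=1/\max_e\nu_e$ and increase each $z_e$ by $\mu_j\nu_e$.

Each round increases some load by $1$, and no load ever exceeds $D+1$. So there are at most $m(D+1)$ rounds. The lengths given to the procedure have polynomial bit size, and hence so do all other numbers.

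Consider the potential $\Phi=\sum_e2^{z_e}$. In every round,
\[
\sum_e2^{z_e}\nu_e\le2\cost_\ell(H_j)\le2Q\vol(\ell)\le2Q\,\Phi .
\]
Since $2^s\le1+s$ for $s\in[0,1]$, round $j$ multiplies $\Phi$ by at most $1+2Q\mu_j$. Let $\mu=\sum_j\mu_j$. At the end, $2^D\le\Phi\le me^{2Q\mu}$, and so $\mu\ge D\ln2/(4Q)$. We output $\sum_j\mu_jH_j/\mu$, which dominates $G$. The same combination of the routings has congestion at most $(D+1)/\mu\le9Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We treat the connected components separately and ignore those with fewer than two terminals. For given lengths, we run the algorithm of Theorem~\ref{thm:oracle} for $J=1,\dots,|V|$ and keep the graph of least cost. We use this procedure in Lemma~\ref{lem:mwu}.

Let $J$ be the least positive integer with $4^J\ge\ln k/\ln\ln k$. Then $J=\Omega(\log\log k)$, and Lemma~\ref{lem:profiles} gives $\bar b_J=O(4^J)$. So the cost is $O(2^J)\vol(\ell)$ for all $\ell$. This proves the first bound. If $G$ itself has genus at most $g$, or has no $K_r$ minor, we get the other two bounds in the same way from the least $J$ with $4^J\ge\ln g/\ln\ln g$, or with $4^J\ge\ln r$. These values of $J$ are among those we try, since $G$ has genus at most $|V|^2$ and no $K_{|V|+1}$ minor.

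It remains to pass from $G$ to $G-U$. Let $G'$ be obtained from $G$ by splitting each terminal into terminals of degree one, one for each incident edge. Thus $G'$ consists of $G-U$, pendant edges and isolated edges. It has the same genus as $G-U$, and it has no $K_r$ minor if $G-U$ has none. When we merge the copies of each terminal, a dominating graph for $G'$ becomes a dominating graph for $G$, and its routing becomes a routing in $G$ with no larger congestion. We run the algorithm on both $G$ and $G'$, and return the result with the smaller congestion.
\end{proof}

\begin{remark}\label{rem:flow}
Up to scaling, one graph can have both our guarantee for cuts and the known guarantee for flows. Let $s=\lceil\sqrt{\log k/\log\log k}\,\rceil$, let $H$ be given by Theorem~\ref{thm:main}, and let $H'$ be the $O(s^2)$-quality flow sparsifier of Makarychev and Makarychev (2010). Then $H''=H+H'/s$ dominates $G$ and can be routed in $G$ with congestion $O(s)$. So $H''$ is an $O(s)$-quality cut sparsifier. The graph $sH''$ contains $H'$, and hence it is an $O(s^2)$-quality flow sparsifier.
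\end{remark}

\section{Lower Bounds and Lipschitz Extendability}\label{sec:lip}

\subsection{A Lower Bound with Few Vertices}

To get lower bounds in terms of $g$ and $r$, we need an instance in which the total number of vertices is small, not only the number of terminals. Following Johnson and Lindenstrauss (1984) and Makarychev and Makarychev (2010), we start from an almost Euclidean subspace of $\ell_1$. We then write down the graph explicitly.

\begin{theorem}\label{thm:lower}
For every $n\ge2$, there is a graph with $n^{O(n)}$ vertices, and a set of terminals, for which every cut sparsifier has quality at least $\sqrt n/512$. Consequently, the first two bounds in Theorem~\ref{thm:main} are optimal up to a constant factor, and some $K_r$-minor-free graphs require quality $\Omega(\sqrt{\log r/\log\log r})$.
\end{theorem}
\begin{proof}
There are an even number $N=O(n)$, $N\ge4$, and a matrix $A\in\{\pm1\}^{N\times n}$ such that
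\begin{equation}\label{eq:euclid}
\|Ax\|_1\ge\tfrac N4\|x\|_2\ge\tfrac N{4\sqrt n}\|x\|_1\qquad\text{for all }x\in\bbR^n .
\end{equation}
This is standard. For a random $A$ and a unit vector $x$, the variables $|(Ax)_j|$ are independent and subgaussian, and their mean lies in $[1/\sqrt2,1]$ by Khintchine's inequality. So $\|Ax\|_1/N\in[1/2,2]$ with probability $1-e^{-\Omega(N)}$. If $N/n$ is a large enough constant, then some $A$ satisfies this at all points of a $\frac1{10}$-net of the unit sphere. It follows that $\|Ax\|_1/N\le20/9$ on the sphere, and then that $\|Ax\|_1/N\ge1/2-2/9>1/4$ on the sphere.

The terminals are the points of $U=\{1,\dots,N\}^n$. The non-terminals are the points $Ax+y\in\mathbb Z^N$ with $x\in U$ and $y\in\{1,\dots,N+1\}^N$. There are $n^{O(n)}$ vertices. Let $x\in U$ and $y\in Y=\{1,\dots,N\}^N$ be uniform and independent, and let $v=Ax+y$. We choose the edge weights so that $\alpha(F)=\alpha_1(F)+\alpha_2(F)$, where
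\[
\alpha_1(F)=\sum_{j=1}^N\Exp\,|F(v+e_j)-F(v)|,\qquad\alpha_2(F)=\frac1N\,\Exp\,|F(v)-F(x)| .
\]

We claim that for each $i$, every extension $F$ of the function $x\mapsto x_i$ satisfies
\begin{equation}\label{eq:hard}
\alpha(F)\ge1/64 .
\end{equation}
Let $Y'=\{2,\dots,N-1\}^N$, so that $|Y'|\ge|Y|/16$. Let $\varphi(s)$ be the average of $F(Ax+y)$ over $y\in Y'$ and $x\in U$ with $x_i=s$. For $x_i<N$ and $y\in Y'$, walk from $Ax+y$ to $A(x+e_i)+y$ by changing the coordinates $1,\dots,N$ in order, each by $\pm1$. The $j$-th step uses the edge between $Ax+y'$ and $Ax+y'+e_j$, where $y'\in Y$ and $y'-y$ depends only on $i$ and $j$. Hence
\[
\sum_{s<N}|\varphi(s+1)-\varphi(s)|\le16N\alpha_1(F).
\]
Since $F(x)=x_i$ on $U$, we also have
\[
\frac1N\sum_s|\varphi(s)-s|\le16N\alpha_2(F).
\]
Therefore, $N/4\le\frac1N\sum_s|s-\varphi(1)|\le16N\alpha(F)$. This proves (\ref{eq:hard}).

Now let $H=(U,\beta)$ be a $Q$-quality cut sparsifier. By Lemma~\ref{lem:coarea} and (\ref{eq:hard}),
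\[
\sum_{\{x,x'\}}\beta_{xx'}\|x-x'\|_1\ge n/64 .
\]
On the other hand, the function $x\mapsto(Ax)_j$ has the extension $F(v)=v_j$, for which $\alpha_1(F)=1$ and $\alpha_2(F)\le1$. By Lemma~\ref{lem:coarea} again,
\[
\sum_{\{x,x'\}}\beta_{xx'}\|A(x-x')\|_1\le2NQ .
\]
By (\ref{eq:euclid}), these two inequalities give $Q\ge\sqrt n/512$.

The graph has at most $|V|$ terminals, genus at most $|V|^2$ and no $K_{|V|+1}$ minor, and $\log|V|=O(n\log n)$. Adding isolated terminals does not change the optimal quality. This proves the remaining claims.
\end{proof}

\subsection{Extending Maps to $\ell_1$}

A metric space is \emph{$M$-doubling} if every ball in it can be covered by $M$ balls of half the radius. Lee and Naor (2005) proved that Lipschitz maps from an $M$-doubling subset of any metric space to any Banach space extend with a loss of $O(\log M)$. When the target is $\ell_1$, we obtain the square root of this bound. As in Makarychev and Makarychev (2010), $\ell_1$ denotes a space of arbitrary finite dimension.

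\begin{theorem}\label{thm:lip}
Let $(V,d)$ be a finite metric space and let $U\subset V$. Every 1-Lipschitz map $f:U\to\ell_1$ has a $Q$-Lipschitz extension to $V$, where
\begin{enumerate}
\item $Q=O(\sqrt{\log M})$ if $U$ is $M$-doubling;
\item $Q=O(\sqrt{\log g/\log\log g})$ if $d$ is a shortest path metric on a graph of genus at most $g$;
\item $Q=O(\sqrt{\log r})$ if $d$ is a shortest path metric on a $K_r$-minor-free graph.
\end{enumerate}
The first bound is optimal up to a constant factor.
\end{theorem}
\begin{proof}
In Case 1, take a maximal $\Delta/8$-separated subset of $U$ and order it at random. Assign each point of $V$ to the first point of this set within distance $\Delta/2$, and make the other points singletons. If $d(y,U)\le\Delta/16$, then the set has a point within distance $\Delta/4$ of $y$, and at most $M^{O(1)}$ points within distance $\Delta$ of $y$. So there is a constant $\frac18$-profile $b=O(\log M)$. In Cases 2 and 3, we use the profiles from Lemma~\ref{lem:profiles}.

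A profile depends only on $(V,d,U)$. So we may apply Theorem~\ref{thm:oracle} to the complete graph on $V$, with lengths $d$ and arbitrary positive weights $\alpha$. Choosing $J$ as in the proof of Theorem~\ref{thm:main}, we get a dominating graph $H$ with $\cost_d(H)\le Q\vol(d)$. We apply Lemma~\ref{lem:coarea} to each coordinate of $f$, and obtain an extension $F$ with
\[
\sum_{\{x,y\}}\alpha_{xy}\|F(x)-F(y)\|_1\le\sum_{\{p,p'\}}\beta_{pp'}\|f(p)-f(p')\|_1\le Q\sum_{\{x,y\}}\alpha_{xy}\,d(x,y).
\]
The values of $F$ lie in the bounding box of $f(U)$. Such extensions form a compact convex set, so the conclusion also holds for nonnegative weights. The left hand side is convex in $F$ and linear in $\alpha$. By the minimax theorem, one extension $F$ satisfies the inequality for all $\alpha$. This extension is $Q$-Lipschitz.

For optimality, consider the graph from Theorem~\ref{thm:lower}. Map its vertices to $\ell_1^N$ by sending a terminal $x$ to $Ax$ and a non-terminal to itself. The image of $U$ lies in an $n$-dimensional subspace, so it is $2^{O(n)}$-doubling. By (\ref{eq:euclid}), the map $Ax\mapsto x\in\ell_1^n$ is $(4\sqrt n/N)$-Lipschitz. The weighted sum of the $\ell_1$ lengths of the edges is at most $2N$. Summing (\ref{eq:hard}) over $i$, we see that every extension of this map has Lipschitz constant at least $n/(128N)$. The ratio of the two constants is $\sqrt n/512$.
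\end{proof}

\section*{References}
\begingroup\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

K. Ball (1992). Markov chains, Riesz transforms and Lipschitz maps. \emph{Geom. Funct. Anal.} 2.

I. Benjamini, H. Duminil-Copin, G. Kozma and A. Yadin (2015). Disorder, entropy and harmonic functions. \emph{Ann. Probab.} 43.

G. C\u{a}linescu, H. Karloff and Y. Rabani (2005). Approximation algorithms for the 0-extension problem. \emph{SIAM J. Comput.} 34.

T. K. Carne (1985). A transmutation formula for Markov chains. \emph{Bull. Sci. Math.} 109.

A. Chang, A. Naor and K. Ren (2025). Random zero sets with local growth guarantees. Extended abstract in \emph{STOC}.

M. Charikar, T. Leighton, S. Li and A. Moitra (2010). Vertex sparsifiers and abstract rounding algorithms. \emph{FOCS}. arXiv:1006.4536.

Q. Chen and W. Zhu (2026). Almost tight hardness of approximation for 0-extension. arXiv:2611.33928.

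J. Conroy and A. Filtser (2025). How to protect yourself from threatening skeletons: optimal padded decompositions for minor-free graphs. \emph{STOC}.

J. Ding, J. R. Lee and Y. Peres (2013). Markov type and threshold embeddings. \emph{Geom. Funct. Anal.} 23.

M. Englert, A. Gupta, R. Krauthgamer, H. R\"acke, I. Talgam-Cohen and K. Talwar (2014). Vertex sparsifiers: new results from old techniques. \emph{SIAM J. Comput.} 43. arXiv:1006.4586.

J. Erickson and K. Whittlesey (2005). Greedy optimal homotopy and homology generators. \emph{SODA}.

J. Fakcharoenphol, C. Harrelson, S. Rao and K. Talwar (2003). An improved approximation algorithm for the 0-extension problem. \emph{SODA}.

T. Figiel, W. B. Johnson and G. Schechtman (1988). Factorizations of natural embeddings of $\ell_p^n$ into $L_r$, I. \emph{Studia Math.} 89.

W. B. Johnson and J. Lindenstrauss (1984). Extensions of Lipschitz mappings into a Hilbert space. \emph{Contemp. Math.} 26.

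J. R. Lee and A. Naor (2005). Extending Lipschitz functions via random metric partitions. \emph{Invent. Math.} 160.

J. R. Lee and A. Sidiropoulos (2010). Genus and the geometry of the cut graph. \emph{SODA}.

T. Leighton and A. Moitra (2010). Extensions and limits to vertex sparsification. \emph{STOC}.

K. Makarychev and Y. Makarychev (2010). Metric extension operators, vertex sparsifiers and Lipschitz extendability. \emph{FOCS}. arXiv:1006.4607.

L. Modica and S. Mortola (1977). Un esempio di $\Gamma^-$-convergenza. \emph{Boll. Un. Mat. Ital. B} 14.

A. Moitra (2009). Approximation algorithms for multicommodity-type problems with guarantees independent of the graph size. \emph{FOCS}.

A. Naor (2026). De-H\"oldering factorization. arXiv:2609.07564.

OpenAI (2026). Metric Markov cotype two of $\ell_1$. Preprint, github.com/openai/math.

H. R\"acke (2008). Optimal hierarchical decompositions for congestion minimization in networks. \emph{STOC}.

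S. Rao (1999). Small distortion and volume preserving embeddings for planar and Euclidean metrics. \emph{SoCG}.

N. Th. Varopoulos (1985). Long range estimates for Markov chains. \emph{Bull. Sci. Math.} 109.
\par\endgroup

\end{document}
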